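\documentclass[twoside]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\poly}{\mathrm{poly}}

\title{Exactly $k$-wise Independent Permutations\\ from Dyadic Splitting, With Application\\ to Designs and Sparse Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider families of permutations of $N$ points in which a random member maps any $k$ distinct points to an exactly uniform tuple of distinct points. Small and efficiently computable families are classical for $k\le3$, and their construction for $k\ge 4$ has been an open problem. We give such a construction for all $N$ and $k$. Its seed has $k\log^{O(1)}N$ bits, and each permutation and its inverse are evaluated in time polynomial in $k$ and $\log N$. The construction splits the points dyadically and replaces the hypergeometric law at each split by a nested sequence of sparse laws with the same low order moments. A second construction attains the optimal seed length $O(k\log N)$ after a setup step of polynomial average cost. For $k=O(N/\log N)$, with a small enough constant, it gives a deterministic algorithm for the sets of $N^{O(k)}$ permutations whose existence was proved by Kuperberg, Lovett and Peled. We deduce explicit block designs and succinct regular sparse matrices.
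\end{abstract}

\section{Introduction}\label{sec:intro}
Limited independence allows a large random object to be replaced by one with a short description. For functions, polynomials of degree below $k$ give exact $k$-wise independence \cite{WC}, and much is known about faster evaluation \cite{Siegel,CPT,Larsen}. Ciphers, designs and regular sparse matrices call for random \emph{permutations}, for which polynomials have had no counterpart.

We write $[N]=\{0,\ldots,N-1\}$ with $N\ge2$, $S_N$ for the permutations of $[N]$, and $(a)_j=a(a-1)\cdots(a-j+1)$. A \emph{$j$-tuple} always consists of $j$ distinct points of $[N]$, and permutations act on it entry by entry.

\begin{definition}\label{def:uniform}
A family $(\pi_s)_{s\in\cS}$ in $S_N$, indexed by a finite set of \emph{seeds}, is \emph{$k$-wise uniform} (or exactly $k$-wise independent) if, for a uniformly random seed and all $k$-tuples $x,y$,
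\[
\Prob\left(\pi_s(x)=y\right)=1/(N)_k .
\]
Its \emph{seed length} is $\log_2|\cS|$. It is \emph{simple} if distinct seeds give distinct permutations.
\end{definition}

\begin{remark}
\begin{enumerate}
\item The seed length is $\Omega(k\log N)$, because $|\cS|\ge(N)_k$.
\item In fact $(N)_k$ divides $|\cS|$, so seeds cannot in general be all bit strings of a given length. Ours are the integers in an efficiently computable range, read in mixed radix.
\end{enumerate}
\end{remark}

Affine and M\"obius maps over a finite field are $2$-wise and $3$-wise uniform. Groups go no further: for $N\ge25$ every $4$-transitive group contains the alternating group \cite{Cameron}. The absence of small explicit families for $k\ge4$ is the starting point of \cite{KNR,AL,KLP,FPY}. Kaplan, Naor and Reingold \cite{KNR} constructed families that are \emph{almost} $k$-wise uniform. Alon and Lovett \cite{AL} showed that suitable sets of $N^{O(k)}$ permutations carry an exact distribution with unequal weights, which can be found by a linear program of size $N^{O(k)}$. Kuperberg, Lovett and Peled \cite{KLP} proved that simple $k$-wise uniform families of size $N^{O(k)}$ exist, by a method that gives no efficient algorithm. The smallest explicit families we know of are those of Finucane, Peled and Yaari \cite{FPY}, whose size bound $k^{2N}$ is exponential in $N$.

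Our main contribution is an explicit and efficiently computable $k$-wise uniform family for every $N$ and $k$, with seed length optimal up to a power of $\log N$. It rests on the \emph{dyadic splitting} that Bah and Tanner \cite{BT} introduced to bound the set of neighbors in a random sparse matrix. They halve a set recursively and express the probability of interest through one hypergeometric factor per split. We use such a factorization to build a distribution: $k$ points test only $k$ moments of each factor, so each factor can be exchanged for a much simpler one. Our second contribution is a correction step which turns an almost uniform family into an exact one and yields the optimal seed length.

Section \ref{sec:main} states these results, and Section \ref{sec:simple} gives their consequence for simple families.

\subsection{Main results}\label{sec:main}
All algorithms below are deterministic and receive $N$ and $k$ as input, with $1\le k\le N$. Time is counted in bit operations.

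\begin{theorem}\label{thm:dyadic}
There is a $k$-wise uniform family with seed length $O(k\log^{10}N)$ for which $\pi_s(p)$ and $\pi_s^{-1}(p)$ are computed from $s$ and $p\in[N]$ in worst case time $\poly(k,\log N)$.
\end{theorem}

\begin{theorem}\label{thm:optimal}
There is a $k$-wise uniform family with seed length $O(k\log N)$ and the following property. A setup algorithm computes one extra bit from the seed, in time $\poly(k,\log N)$ on average over the seeds and $N^{O(k)}$ in the worst case. Given the seed and this bit, $\pi_s(p)$ is computed in worst case time $\poly(k,\log N)$.
\end{theorem}

For fixed $k$ we obtain polynomial size together with worst case efficiency, as affine maps do for $k=2$.

\begin{theorem}\label{thm:fixed}
For each fixed $k$ there is a $k$-wise uniform family with $N^{O(k^2)}$ seeds for which $\pi_s(p)$ and $\pi_s^{-1}(p)$ are computed in worst case time $(\log N)^{O_k(1)}$.
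\end{theorem}

\subsection{Implications for simple families}\label{sec:simple}
Repeated members can be removed at little cost, which makes the existence theorem of \cite{KLP} for permutations algorithmic in the following range.

\begin{corollary}\label{cor:simple}
There is a constant $\epsilon>0$ such that, for $k\le\epsilon N/\log N$, a $k$-wise uniform subset of $S_N$ of size $N^{O(k)}$ can be listed in time $N^{O(k)}$. The family in Theorem \ref{thm:dyadic} can be taken simple if $k\le\epsilon N/\log^{10}N$, and so can the family in Theorem \ref{thm:fixed} if $N$ is large in terms of $k$.
\end{corollary}

Section \ref{sec:derivation} compares these results with earlier ones and proves the lemmas behind them. Section \ref{sec:apps} gives applications. Section \ref{sec:proof} proves Theorems \ref{thm:dyadic} and \ref{thm:optimal} and Corollary \ref{cor:simple}. The Appendix contains the alternative construction needed for Theorem \ref{thm:fixed}.

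\section{Discussion and derivation of the main results}\label{sec:derivation}
We first explain where the difficulty lies and which ingredients are borrowed, and then turn to the lemmas.

\subsection{Discussion on main results}
Table \ref{tab:compare} lists the exact families for $k\ge4$. We do not obtain seed length $O(k\log N)$ together with \emph{worst case} time $\poly(k,\log N)$ for growing $k$. We have not optimized the exponent $10$ or the running times.

\begin{table}[h]
\centering
\caption{Exactly $k$-wise uniform families, $k\ge4$.}
\label{tab:compare}
\begin{tabular}{lll}
\hline
Family & Seed length & Access\\
\hline
\cite{KLP} & $O(k\log N)$ & existence only\\
\cite{FPY} & $O(N\log k)$ & explicit recursion\\
Theorem \ref{thm:dyadic} & $O(k\log^{10}N)$ & $\poly(k,\log N)$, worst case\\
Theorem \ref{thm:optimal} & $O(k\log N)$ & $\poly(k,\log N)$, on average\\
Theorem \ref{thm:fixed} & $O(k^2\log N)$ & $(\log N)^{O_k(1)}$, worst case\\
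\hline
\end{tabular}
\end{table}

Local access to a random object through a binary tree of counts is well known \cite{GGN}. Granboulan and Pornin \cite{GP} evaluate a uniform permutation in this way, drawing hypergeometric counts from an unlimited supply of random bits, and we use the same shuffle. The recursion of \cite{FPY} also halves the domain.

The obstacle to a short seed is that hypergeometric probabilities can be as small as $2^{-\Omega(N)}$, so even one count cannot be an exact function of a short uniform seed. Carath\'eodory's theorem, a standard tool for small sample spaces \cite{KM}, gives a sparse law with the same first $k$ moments, but with uncontrolled denominators. Lemma \ref{lem:splitter}, the main new step, fixes the denominators. It also arranges the seed in digits so that a split met by $j$ of the $k$ points needs only $j+1$ of its digits to be random. This keeps the total seed length nearly linear in $k$.

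Theorem \ref{thm:optimal} draws on three further ideas. Alon and Lovett \cite{AL} observed that a sufficiently accurate almost uniform distribution is close to an exact one. Signed solutions with small integer coefficients appear in \cite{GJ,Wilson} and in the local decodability condition of \cite{KLP}, of which Lemma \ref{lem:decoder} is a version. Confining an expensive exact computation to a rare event is a device from perfect sampling, see \cite{GLMP}. Proposition \ref{pro:correct} combines these so that all seeds keep equal weight.

\subsection{Key Lemmas}\label{sec:tools}
Let $L=\lceil\log_2N\rceil$. Level $0$ of the \emph{dyadic tree} consists of the interval $[N]$. An interval of size $n\ge2$ has as children its first $n'=\lceil n/2\rceil$ and its last $n''=\lfloor n/2\rfloor$ points. A singleton is carried unchanged to the next level. Each level partitions $[N]$, and level $L$ consists of singletons. As in \cite{BT}, only the two sizes $\lfloor N/2^d\rfloor$ and $\lceil N/2^d\rceil$ occur at level $d$. We write $n_v$ for the size of node $v$.

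Fix $2\le n\le N$ and $0\le b\le n$. The number of points that a uniform $b$-subset of a node has in the left child follows the law
\[
P(c)=P_{n,b}(c)=\binom{n'}{c}\binom{n''}{b-c}\binom nb^{-1}
\]
on the integer interval $I=[\max(0,b-n''),\min(n',b)]$. Note that $|I|\le N$. For weights $\nu$ on $I$ put $\langle f,\nu\rangle=\sum_cf(c)\nu(c)$. We say that $\nu$ is \emph{exact to degree $j$} if $\langle f,\nu\rangle=\langle f,P\rangle$ for all polynomials $f$ of degree at most $j$.

\begin{lemma}\label{lem:split}
For $0\le t'\le n'$, $0\le t''\le n''$ and $t=t'+t''$,
\begin{equation}\label{eq:split}
\sum_{c\in I}P(c)\,\frac{(c)_{t'}}{(n')_{t'}}\,\frac{(b-c)_{t''}}{(n'')_{t''}}=\frac{(b)_t}{(n)_t}.
\end{equation}
\end{lemma}

\begin{IEEEproof}
Both sides are the probability that a uniform $b$-subset contains $t'$ given points of the left child and $t''$ given points of the right child.
\end{IEEEproof}

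Enumerate $I$ as $a_0,a_1,\ldots$ by starting at the mode $a_0=\lfloor(b+1)(n'+1)/(n+2)\rfloor$, going up to the end of $I$, and then going down from $a_0-1$. The set of \emph{anchors} $A_j=\{a_i:i\le j\}$ consists of consecutive integers, and equals $I$ when $j\ge|I|-1$. For $c,c+1\in I$,
\[
\frac{P(c+1)}{P(c)}=\frac{(n'-c)(b-c)}{(c+1)(n''-b+c+1)},
\]
and all four factors lie in $[1,N]$. Since $P(a_0)\ge1/N$, it follows that
\begin{equation}\label{eq:anchor}
P(a_i)\ge N^{-2i-1}.
\end{equation}

\begin{lemma}\label{lem:sparse}
In time $\poly(k,\log N)$ one can compute a rational probability distribution $\nu^*$ on $I$ that is exact to degree $k$, has at most $2k+2$ atoms, and satisfies $\nu^*(a_i)\ge N^{-2i-1}$ for all $a_i\in A_k$.
\end{lemma}

\begin{IEEEproof}
Remove mass $N^{-2i-1}$ from $P$ at each $a_i\in A_k$. By \eqref{eq:anchor} the remainder is nonnegative, and its total mass is at least $1/3$. After normalization its first $k$ moments form a point of
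\[
K=\mathrm{conv}\{(c,c^2,\ldots,c^k):c\in I\}.
\]
This point is computable from \eqref{eq:split} with $t''=0$, factorial moments of order above $n'$ being zero.

We use the algorithmic Carath\'eodory theorem \cite[Theorems 6.4.9 and 6.5.11]{GLS}. Given an oracle for exact linear optimization over a rational polytope in $\mathbb R^k$, it writes any rational point of the polytope as a convex combination of at most $k+1$ vertices. Its time is polynomial in $k$ and in the bit lengths of the point and of a vertex.

Optimizing over $K$ means maximizing a polynomial of degree at most $k$ over $I$. The maximum is attained at an endpoint or within distance one of a real root of the derivative, and Sturm sequences with bisection locate these roots in polynomial time. We may therefore replace the remainder by $k+1$ atoms with the same mass and moments. Restoring the removed mass gives $\nu^*$.
\end{IEEEproof}

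Define moduli, which depend on $n$ but not on $b$, by
\[
m_0=N^4,\qquad m_j=N^4\max(n-j+1,1)\quad(j\ge1).
\]
Put $Q_j=m_0\cdots m_j$. Then $Q_j\ge N^{4j+4}$, and $(n)_t$ divides $Q_j$ whenever $t\le\min(j,n)$.

\begin{lemma}[Graded splitting]\label{lem:splitter}
There is a map from digits $(u_0,\ldots,u_k)\in[m_0]\times\cdots\times[m_k]$ to a count $c\in I$, computable in time $\poly(k,\log N)$, and there are probability distributions $\nu_k,\ldots,\nu_0,\nu_{-1}$ on $I$, such that:
\begin{enumerate}
\item $\nu_j$ depends on the digits only through $u_{j+1},\ldots,u_k$, and $\nu_{-1}$ is the point mass at $c$;
\item for $0\le j\le k$ and all values of the digits, $\nu_j$ is exact to degree $j$;
\item for $0\le j\le k$, the average of $\nu_{j-1}$ over $u_j$ is $\nu_j$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
\emph{Completion.} For $a\in A_j$ let $\Lambda_a$ be the Lagrange polynomial of degree $|A_j|-1$ that is $1$ at $a$ and $0$ on the rest of $A_j$. Any weights $w$ on $I\setminus A_j$ have a unique extension to $I$ that is exact to degree $j$, namely
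\begin{equation}\label{eq:complete}
w(a)=\langle\Lambda_a,P\rangle-\sum_{c\in I\setminus A_j}w(c)\Lambda_a(c),\qquad a\in A_j.
\end{equation}
Indeed, either the $\Lambda_a$ span the polynomials of degree at most $j$, or $A_j=I$ and the extension is $P$. We call this extension the \emph{$j$-completion}. It has two further properties.

First, $\Lambda_a$ takes integer values on the consecutive integers $A_j$, so it is an integer combination of the polynomials $\binom ct$ with $t<|A_j|$. By \eqref{eq:split} the mean of $\binom ct$ under $P$ is $\binom bt(n')_t/(n)_t$, a multiple of $1/Q_j$. Hence, if the given weights are multiples of $1/Q_j$, so are the completed ones.

Second, $|\Lambda_a|\le N^j$ on $I$. Changing each given weight by at most $1/Q_j$ therefore changes each anchor weight by at most
\begin{equation}\label{eq:drift}
N^{j+1}/Q_j\le N^{-3j-3}.
\end{equation}

\emph{Construction.} Round the weights of $\nu^*$ outside $A_k$ down to multiples of $1/Q_k$, and let $\nu_k$ be their $k$-completion. For $j=k,\ldots,1$ set
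\[
\nu_{j-1}(c)=\frac1{Q_{j-1}}\left\lfloor\frac{Q_j\nu_j(c)+u_j}{m_j}\right\rfloor,\qquad c\notin A_{j-1},
\]
and take the $(j-1)$-completion. Every $\nu_j$ is exact to degree $j$, so it has total mass one, and its weights are multiples of $1/Q_j$.

\emph{Nonnegativity.} Rounding keeps nonnegative weights nonnegative, so only anchors need checking. The distribution preceding $\nu_j$ is exact to degree $j$ and thus satisfies \eqref{eq:complete}. Passing to $\nu_j$ changes its weights outside $A_j$ by at most $1/Q_j$, so \eqref{eq:drift} applies. A point $a_i\in A_j$ has been an anchor at all stages $k,\ldots,j$, and $j\ge i$. Its weight has therefore moved from $\nu^*(a_i)$ by at most
\[
\sum_{h\ge i}N^{-3h-3}\le\tfrac87N^{-3i-3}\le N^{-2i-1}\le\nu^*(a_i).
\]

\emph{Averaging.} For every integer $w$ we have $\sum_{u\in[m]}\lfloor(w+u)/m\rfloor=w$. So for $j\ge1$ the average of $\nu_{j-1}$ agrees with $\nu_j$ outside $A_{j-1}$. Both are exact to degree $j-1$, hence they agree everywhere. Finally, divide $[m_0]$ into consecutive intervals of lengths $Q_0\nu_0(c)$, and output the $c$ whose interval contains $u_0$. This gives property 3 for $j=0$.

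Zero weights round to zero, so every $\nu_j$ is supported on the atoms of $\nu^*$. The time bound follows.
\end{IEEEproof}

The digits will be supplied by hash functions with values in $\Z_{m_j}$. The next lemma provides these without factoring the modulus.

\begin{lemma}\label{lem:hash}
For $2\le m\le N^5$ and $1\le q\le N$ there is a family of functions $[N]\to\Z_m$, with seed length $O(qL^7)$ and evaluation time $\poly(q,L)$, whose values at any $q$ points are independent and uniform.
\end{lemma}

\begin{IEEEproof}
Let $R$ be least such that the product of the primes up to $R$ exceeds $2^{5L^3}$. Chebyshev's bound gives $R=O(L^3)$. Let $G(z)=\prod_{r\le R\text{ prime}}(z^r-1)$, a monic polynomial of degree $O(L^6)$. Identify $a\in[N]$ with the polynomial $a(z)$ of degree below $L$ whose coefficients are its binary digits. Let $V(a)$ list the coefficients of $1,a(z),\ldots,a(z)^{q-1}$ in $\Z_m[z]/(G)$. The seed is a uniform vector over $\Z_m$, and the value at $a$ is its inner product with $V(a)$.

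Let $p$ be a prime factor of $m$. Since $p\prod_{i=1}^{L-1}(p^i-1)\le 2^{5L^3}$, some prime $r\le R$ does not divide this number. A primitive $r$th root of unity $\zeta$ over $\F_p$ then has degree at least $L$. It is a root of $G$, and $a\mapsto a(\zeta)$ is injective. By Vandermonde's determinant, any $q$ of the vectors $V(a)$ are linearly independent modulo $p$. As this holds for every $p\mid m$, the linear map from the seed to the $q$ values is onto $\Z_m^q$, and so its output is uniform.
\end{IEEEproof}

To \emph{split a level} whose nodes carry counts $0\le b_v\le n_v$, proceed as follows. For each size $n\ge2$ at that level and each $0\le j\le k$, draw an independent function $h_{n,j}$ from Lemma \ref{lem:hash} with modulus $m_j$ and
\[
q=q_j:=\lfloor k/\max(j,1)\rfloor .
\]
A node $v$ with $n_v\ge2$ applies Lemma \ref{lem:splitter} for $(n_v,b_v)$ to the digits $u_j=h_{n_v,j}(\min v)$ and obtains $c_v$. Its children receive the counts $c_v$ and $b_v-c_v$. Singletons keep their counts.

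\begin{lemma}\label{lem:level}
Fix the counts of a level. Attach a polynomial $f_v$ to each of its nodes of size at least two, with $\sum_v\deg f_v\le k$. Then
\[
\E\prod_vf_v(c_v)=\prod_v\langle f_v,P_{n_v,b_v}\rangle .
\]
\end{lemma}

\begin{IEEEproof}
Let $\nu_{v,j}$ be the distributions of Lemma \ref{lem:splitter} at $v$, and put $\Phi_j=\prod_v\langle f_v,\nu_{v,j}\rangle$. The claim is that $\E\Phi_{-1}=\Phi_k$. Fix $0\le j\le k$ and condition on the functions $h_{n,i}$ with $i>j$, which determine $\Phi_j$.

If $\deg f_v<\max(j,1)$, the factor of $v$ is the same in $\Phi_{j-1}$ and $\Phi_j$. This follows from property 2 when $j\ge1$, and from $f_v$ being constant when $j=0$. At most $q_j$ nodes remain, so their digits $u_j$ are independent and uniform. Their factors in $\Phi_{j-1}$ are thus independent, and by property 3 their means are the corresponding factors of $\Phi_j$. Hence $\E\Phi_{j-1}=\E\Phi_j$.
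\end{IEEEproof}

The last two lemmas serve Theorem \ref{thm:optimal}, and in them we assume $N\ge4k$. For a signed measure $\delta$ on $S_N$ and tuples $x,y$ of equal length, possibly zero, write $\delta(x\to y)=\delta(\{\sigma:\sigma(x)=y\})$.

Let $\cR$ be the set of triples $r=(a,z,\alpha)$ with $2k\le a\le4k$, $z$ a $4k$-tuple and $\alpha\in[(4k)!]$. Let $\sigma_r$ permute the first $a$ entries of $z$ by the element of $S_a$ numbered $\alpha\bmod a!$, and fix all other points. For each $a$ there are $Z=(N)_{4k}(4k)!$ triples.

\begin{lemma}\label{lem:signed}
There are integers $w_r$ with $|w_r|\le N^{2k}$, computable in time $\poly(k,\log N)$, such that for all $j$-tuples $x,y$ with $j\le2k$,
\[
\frac1Z\sum_{r\in\cR}w_r\mathbf 1[\sigma_r(x)=y]=\frac1{(N)_j}.
\]
\end{lemma}

\begin{IEEEproof}
For $2k\le a\le N$ let $\mu_a$ be the law of a uniform permutation of a uniform $a$-subset of $[N]$. Suppose that $x$ and $y$ agree in $f$ positions, and that the other $e=j-f$ positions involve $g$ distinct points. Then $e\le g\le2e$, and these points differ from the $f$ fixed ones. The subset must contain all $g$ of them. Conditioning on the number $i$ of fixed points that it contains gives
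\[
\mu_a(x\to y)=\sum_{i=0}^f\binom fi\frac{(a)_{g+i}\,(N-a)_{f-i}}{(N)_{g+f}\,(a)_{e+i}} .
\]
Since $(a)_{g+i}/(a)_{e+i}=(a-e-i)_{g-e}$, this is a polynomial in $a$ of degree at most $g-e+f\le2k$. Its value at $a=N$ is $1/(N)_j$. So for $r=(a,z,\alpha)$ we let $w_r$ be the value at $N$ of the Lagrange polynomial for the node $a$ among $2k,\ldots,4k$. This is an integer because the nodes are consecutive.
\end{IEEEproof}

Let $M_\sigma$ be the permutation matrix of $\sigma$ acting on $k$-tuples, so that $M_\sigma M_\tau=M_{\sigma\tau}$. Put $M_\delta=\sum_\sigma\delta(\sigma)M_\sigma$, and let $J$ be the average of $M_\sigma$ over $S_N$. A family is $k$-wise uniform exactly when $\E_sM_{\pi_s}=J$. Let $\cI$ be the set of all $\iota=(x,y,y',r)$, where $r\in\cR$ and $x,y,y'$ are tuples of a common length at most $k$.

\begin{lemma}\label{lem:decoder}
There are an absolute integer $C_0$ and integers $\kappa_\iota$ with $|\cI|\cdot|\kappa_\iota|\le N^{C_0k}$ such that every signed measure $\delta$ satisfies
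\begin{equation}\label{eq:decoder}
M_\delta=\frac1Z\sum_{\iota=(x,y,y',r)}\kappa_\iota\,\delta(x\to y)\,M_{\sigma_r}.
\end{equation}
Each $\kappa_\iota$ is computable in time $(2k)^{O(k)}\poly(\log N)$.
\end{lemma}

\begin{IEEEproof}
We use two standard facts about the irreducible characters $\chi_\lambda$ of $S_N$, see \cite{JK}. By Young's rule, the constituents of $\sigma\mapsto M_\sigma$ are the $\lambda$ with $\lambda_1\ge N-k$. By the determinantal formula, if $\lambda$ has $l$ parts then
\[
\chi_\lambda=\sum_{\omega\in S_l}\mathrm{sgn}(\omega)\,\xi_{(\lambda_i-i+\omega(i))_{i=1}^l}.
\]
Here $\xi_\mu(\sigma)$ counts the sequences of disjoint $\sigma$-invariant sets of sizes $\mu_2,\ldots,\mu_l$, and $\xi_\mu=0$ if some $\mu_i<0$.

Put $\psi=\sum_{\lambda_1\ge N-k}\chi_\lambda(1)\chi_\lambda$. For uniform $\sigma$, the matrix $\E\,\psi(\sigma)M_\sigma$ is the sum of the projections onto all isotypic components, which is the identity.

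In every term $\xi_\mu$ above, the sets have total size at most $k$. Let $y$ list their union in increasing order. The indicator that all of them are invariant is the sum of $\mathbf 1[\sigma(y)=y']$ over the rearrangements $y'$ of $y$ that respect the sets. Therefore
\[
\psi(\sigma)=\sum_{y,y'}\gamma(y,y')\,\mathbf 1[\sigma(y)=y']
\]
with integer coefficients. Each $\gamma(y,y')$ is a sum of $(2k)^{O(k)}$ terms $\pm\chi_\lambda(1)$, where $\chi_\lambda(1)\le N^k$ is given by the same formula.

Now let $\tau\in S_N$. Then
\begin{align*}
M_\tau&=\E\,\psi(\sigma)M_{\sigma\tau}=\E\,\psi(\sigma\tau^{-1})M_\sigma\\
&=\sum_{x,y,y'}\gamma(y,y')\,\mathbf 1[\tau(x)=y]\;\E\big(\mathbf 1[\sigma(x)=y']M_\sigma\big).
\end{align*}
Each entry of $\mathbf 1[\sigma(x)=y']M_\sigma$ is either zero or the indicator that $\sigma$ takes given values at no more than $2k$ points. By Lemma \ref{lem:signed}, the last expectation may be replaced by the signed average over $\cR$. Summing against $\delta(\tau)$ gives \eqref{eq:decoder} with $\kappa_\iota=\gamma(y,y')\,w_r\,\mathbf 1[\sigma_r(x)=y']$.
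\end{IEEEproof}

\section{Designs, ciphers and sparse matrices}\label{sec:apps}
We record three settings in which exactness transfers a property of uniform permutations with no error term.

\subsection{Block designs}
A $t$-design is a list of $b$-subsets of $[N]$, repetitions allowed, in which all $t$-subsets are covered equally often.

\begin{corollary}
For all $1\le t\le b\le N$, a $t$-design with $N^{O(t)}$ blocks of size $b$ can be listed in time $N^{O(t)}$. There is also one with $2^{O(t\log^{10}N)}$ blocks in which membership in a given block is decided in time $\poly(t,\log N)$.
\end{corollary}

\begin{IEEEproof}
Take the blocks $\{p:\pi_s(p)<b\}$ from Theorem \ref{thm:optimal} or \ref{thm:dyadic} with $k=t$. Every $t$-subset lies in a fraction $(b)_t/(N)_t$ of them.
\end{IEEEproof}

\subsection{Perfect decorrelation}
Consider a distinguisher that makes $k$ adaptive queries to $\pi$ and $\pi^{-1}$, and fix its coins. It sees a given transcript exactly when $\pi$ takes prescribed values at no more than $k$ points. Its view therefore has the same law for our families as for a uniform permutation. In the language of \cite{Vaudenay}, Theorem \ref{thm:dyadic} gives polynomial time ciphers with perfect decorrelation of order $k$ on every domain.

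\subsection{Sparse matrices with fixed row and column sums}
The matrices of \cite{BT} have $d$ nonzeros per column and unconstrained rows. To obtain an $n\times N$ matrix that also has row sums $d'=dN/n$, take a permutation $\pi$ of $[dN]$ and, for each $e\in[dN]$, add one to the entry in row $\lfloor\pi(e)/d'\rfloor$ and column $\lfloor e/d\rfloor$. For uniform $\pi$ this is the configuration model.

If $\pi$ is $kd$-wise uniform, any $k$ columns have exactly their joint law in that model. Tail bounds for their set of neighbors, and union bounds for expansion of sets of size at most $k$, then hold with unchanged constants. By Theorem \ref{thm:dyadic} the matrix is stored in $O(kd\log^{10}(dN))$ bits, and its rows and columns can both be listed in time $\poly(kd,\log N)$ per nonzero.

\section{Proof of main results}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:dyadic}}
\emph{The family.} We set $\pi=\tau_{L-1}\circ\cdots\circ\tau_0$, where round $\ell$ defines $\tau_\ell$ as follows. Give each node $v$ at level $\ell$ the count $b_v=\lceil n_v/2\rceil$. Split the levels $\ell,\ldots,L-1$ in turn, with independent hash functions for every round and level. Each singleton at level $L$ ends with count $0$ or $1$, and we call its point \emph{marked} in the latter case. A node $v$ at level $\ell$ contains exactly $\lceil n_v/2\rceil$ marked points. If $n_v\ge2$, then $\tau_\ell$ maps these points in order onto the left child of $v$, and the unmarked points in order onto the right child. Singletons at level $\ell$ are fixed.

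\emph{Cost.} Descending from level $\ell$ to a point $p$ and adding the counts of left siblings gives the mark of $p$ and its rank among the points with the same mark. This determines $\tau_\ell(p)$. A descent guided by the counts finds the point with a given mark and rank, which inverts $\tau_\ell$. So $\pi$ and $\pi^{-1}$ each need at most $L^2$ calls to Lemma \ref{lem:splitter}.

There are at most $2L^2$ combinations of a round, a level and a size. Since $\sum_jq_j=O(k\log2k)$, Lemma \ref{lem:hash} gives seed length $O(kL^9\log2k)=O(k\log^{10}N)$.

\emph{One round.} Fix $\ell$ and a set $T$ of at most $k$ points, and put $t_v=|T\cap v|$. For $\ell\le d\le L$ define
\[
Y_d=\prod_{v\text{ at level }d}\frac{(b_v)_{t_v}}{(n_v)_{t_v}} .
\]
Condition on the counts at level $d<L$. The two children of a node $v$ contribute to $Y_{d+1}$ the polynomial in $c_v$ that appears in \eqref{eq:split}, and its degree is $t_v$. Singletons contribute the same factor to $Y_d$ and $Y_{d+1}$. As $\sum_vt_v\le k$, Lemmas \ref{lem:level} and \ref{lem:split} show that the conditional mean of $Y_{d+1}$ is $Y_d$.

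Now $Y_L$ is the indicator that all points of $T$ are marked, so this event has probability $Y_\ell$. That is also its probability when every node at level $\ell$ marks a uniform $\lceil n_v/2\rceil$-subset independently. By inclusion and exclusion, the marks of any $k$ points have the same joint law in the two experiments.

\emph{All rounds.} Fix $k$-tuples $x,y$, and now let $t_v$ be the number of entries of $y$ in $v$. Put
\[
D_\ell=\prod_{v\text{ at level }\ell}(n_v)_{t_v}.
\]
Let $\mathcal E_\ell$ be the event that, for every $i$, the first $\ell$ rounds move $x_i$ into the node at level $\ell$ that contains $y_i$. Since $\tau_\ell$ preserves these nodes, $\mathcal E_{\ell+1}\subseteq\mathcal E_\ell$.

Condition on any outcome of the first $\ell$ rounds in which $\mathcal E_\ell$ holds. Then $\mathcal E_{\ell+1}$ prescribes the marks of $k$ fixed points. In a node of size $n\ge 2$ it requires $t'$ given points to be marked and $t''$ to be unmarked, where $t'$ and $t''$ count the entries of $y$ in the two children. For a uniform $n'$-subset this has probability $(n')_{t'}(n'')_{t''}/(n)_{t'+t''}$. By the previous step, $\Prob(\mathcal E_{\ell+1}\mid\mathcal E_\ell)=D_{\ell+1}/D_\ell$. The product telescopes, and
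\[
\Prob(\pi(x)=y)=\Prob(\mathcal E_L)=\frac{D_L}{D_0}=\frac1{(N)_k}.
\]
This proves the theorem.\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{thm:optimal}}
If $N<4k$ then $N!\le N^{4k}$, and we use all of $S_N$, numbered in the factorial number system. So let $N\ge4k$. The \emph{error} of a family $(\pi_s)_{s\in\cS}$ is the signed measure $\delta$ equal to the uniform law on $S_N$ minus the law of $\pi_s$.

\begin{proposition}\label{pro:correct}
Let $1/\eta\ge2$ be an integer. Suppose that $|\delta(x\to y)|\le\eta N^{-C_0k}$ for all tuples of length at most $k$. Then there is a $k$-wise uniform family with $|\cS|^2N^{O(k)}/\eta$ seeds. Each seed specifies some $s\in\cS$ and $r\in\cR$, and its permutation is either $\pi_s$ or $\sigma_r\pi_s$. For all but a fraction $3\eta$ of the seeds, the choice is made by comparing part of the seed with two fixed numbers. For the others it is computed from one coefficient $\kappa_\iota$, at most $k$ values of $\pi_s^{-1}$, and one number $\delta(\cdot\to\cdot)$.
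\end{proposition}

\begin{IEEEproof}
Let $W=2Z(N)_k|\cS|/\eta$. A seed consists of
\[
s\in\cS,\quad \iota\in\cI,\quad r'\in\cR,\quad\beta\in\{0,1\},\quad u\in[W].
\]
Write $\iota=(x,y,y',r)$ and $\rho=(\sigma_{r'})^\beta$, and put
\[
\theta=\frac{|\cI|\,\kappa_\iota}{Z}\;\delta\big(\pi_s^{-1}(x)\to\rho^{-1}(y)\big).
\]
The permutation $\pi$ of this seed is $\sigma_r\pi_s$ if $u<(\frac12+\theta)W$, and $\pi_s$ otherwise.

We have $|\theta|\le\eta$. Every number $\delta(\cdot\to\cdot)$ here is a multiple of $1/((N)_k|\cS|)$, so $(\frac12+\theta)W$ is an integer in $[0,W]$. Averaging over $u$ therefore gives
\begin{equation}\label{eq:average}
\E_uM_\pi=\tfrac12(M_{\sigma_r}+\mathrm{Id})M_{\pi_s}+\theta\,(M_{\sigma_r}-\mathrm{Id})M_{\pi_s}.
\end{equation}
Since $r$ is uniform in $\cR$ and independent of $s$, the first term has mean $(\E M_\rho)(\E M_{\pi_s})$.

For the second term fix $s$ and $\rho$, and let $\delta'$ be the image of $\delta$ under $\tau\mapsto\rho\tau\pi_s^{-1}$. Then $\delta'(x\to y)=\delta(\pi_s^{-1}(x)\to\rho^{-1}(y))$, and Lemma \ref{lem:decoder} gives
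\[
\E_\iota\,\theta M_{\sigma_r}=M_{\delta'}=M_\rho M_\delta M_{\pi_s}^{-1}.
\]
As $\delta$ has total mass zero, taking column sums shows that $\E_\iota\theta=0$. So the second term of \eqref{eq:average} has mean $(\E M_\rho)M_\delta$. Altogether,
\[
\E M_\pi=(\E M_\rho)\big(\E M_{\pi_s}+M_\delta\big)=(\E M_\rho)J=J .
\]

Finally, $\theta$ is needed only when $|u-W/2|\le\eta W$. This has probability at most $2\eta+1/W\le3\eta$.
\end{IEEEproof}

We apply the proposition to the following family, which comes from Kassabov's expanders \cite{Kassabov} and from \cite{KNR}. We quote it in the form given in \cite{MOP}.

\begin{theorem}[\cite{Kassabov,KNR}]\label{thm:knr}
For all $N$, $k$ and $\varepsilon>0$ there is an explicit family in $S_N$ with $\poly(N^k/\varepsilon)$ seeds under which the image of every $k$-tuple is within total variation distance $\varepsilon$ of uniform. Its members are evaluated at a point in time $\poly(k\log(N/\varepsilon))$.
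\end{theorem}

Take $\varepsilon=N^{-k}/2$, and let $B$ be the mean of $M_\sigma$ over this family. The operator norm of $B-J$ on $\ell_1$ is at most $N^{-k}$. Let $\pi_s$ be the composition of $C$ independent members, for a constant $C$ to be chosen. Since $BJ=JB=J^2=J$, its error satisfies
\[
M_\delta=J-B^C=-(B-J)^C .
\]
Every column of $M_\delta$ thus has $\ell_1$ norm at most $N^{-Ck}$. Hence $|\delta(x\to y)|\le N^{-Ck}$ for all tuples of length at most $k$.

To compute $\delta(x\to y)$ we find $B$ by running through the seeds of \emph{one} factor, and then take its $C$th power. Values of $\pi_s^{-1}$ are found by search. Together with $\kappa_\iota$, this takes time $N^{C_1k}\poly(C,k,\log N)$ for an absolute integer $C_1\ge1$ that does not depend on $C$.

Choose $C=C_0+C_1$ and $\eta=N^{-C_1k}$. Proposition \ref{pro:correct} gives a $k$-wise uniform family with $N^{O(k)}$ seeds. The setup bit records whether the permutation is $\pi_s$ or $\sigma_r\pi_s$. The slow computation is needed for at most a fraction $3N^{-C_1k}$ of the seeds, so the average setup time is $\poly(k,\log N)$. Once the bit is known, an evaluation applies $C$ members of the family in Theorem \ref{thm:knr} and possibly $\sigma_r$, which moves at most $4k$ points.\hfill$\blacksquare$

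\subsection{Proof of Corollary \ref{cor:simple}}
Let $(\pi_s)_{s\in\cS}$ be $k$-wise uniform. Put $k'=k+\lceil L^{-1}\log_2|\cS|\rceil$ and suppose that $k'L\le\lfloor N/2\rfloor$. This holds in each case of the corollary. We construct a simple family with $2^{kL}|\cS|$ seeds.

Let $H$ be the group generated by the swaps of $2i$ and $2i+1$ for $i<\lfloor N/2\rfloor$. Every coset $H\pi$ has a unique element $\bar\pi$ with $\bar\pi^{-1}(2i)<\bar\pi^{-1}(2i+1)$ for all these $i$. A value of $\bar\pi$ is computed from one value of $\pi$ and one of $\pi^{-1}$.

The field $\F_{2^L}$ can be constructed in polynomial time \cite{Shoup}. Let $f$ be a polynomial over it of degree below $k'$ whose $k$ lowest coefficients form the new part of the seed and whose other coefficients spell out $s$. Concatenate the $L$-bit values of $f$ at successive field elements. The first $\lfloor N/2\rfloor$ bits select swaps and so define $h_f\in H$. The new permutation is $h_f\bar\pi_s$.

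Given $s$, any $k$ of these bits are independent and uniform. So a $k$-tuple has the same image law under $h_f\bar\pi_s$ as under a uniform element of $H\pi_s$, and averaging over $s$ makes this law uniform. Conversely, the permutation $h_f\bar\pi_s$ determines its coset, hence $\bar\pi_s$ and $h_f$. From $h_f$ we read $k'$ values of $f$, which determine $f$ and therefore the whole seed. The family is thus simple.

For Theorems \ref{thm:dyadic} and \ref{thm:fixed} the evaluation times are preserved in both directions. For Theorem \ref{thm:optimal} we run through all seeds and tabulate each permutation, in total time $N^{O(k)}$.\hfill$\blacksquare$

\section{Appendix}\label{sec:appendix}

\subsection{Proof of Theorem \ref{thm:fixed}}
We replace Theorem \ref{thm:knr} by a Feistel network \cite{LR}, whose error can be computed quickly for every seed. If $N$ is bounded in terms of $k$, Theorem \ref{thm:optimal} already suffices, so let $N$ be large.

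Put $m=\lfloor\sqrt N\rfloor$. The first $m^2$ points and the last $m^2$ points form two \emph{windows}. They cover $[N]$, and each omits at most $2m$ points. Identify each window with $\Z_m^2$ by division with remainder. Choose $w$ with $m^2\le2^w<2m^2$. A \emph{round function} is a random polynomial of degree below $k$ over $\F_{2^w}$, with its argument and value read as integers. Modulo $m$, its values at any $k$ arguments are independent, and each is within $1/m$ of uniform in total variation.

A \emph{block} applies to the points $(p,q)$ of the first window the three updates
\[
p\leftarrow p+f_1(q),\qquad q\leftarrow q+f_2(p),\qquad p\leftarrow p+f_3(q),
\]
and then does the same in the second window. All six round functions are independent.

\emph{Size of the error.} Follow at most $k$ distinct points of a window. After the first update their $p$-coordinates are distinct, except with probability $O(k^2/m)$. The second update then makes the $q$-coordinates independent and nearly uniform, and hence distinct except with probability $O(k^2/m)$. The third makes the $p$-coordinates independent and nearly uniform given these. The images are therefore within $O(k^2/m)$ of independent uniform points of the window.

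Consequently, after the first half of a block, all entries of a given $k$-tuple lie in the second window except with probability $O(k^2/m)$. After the second half, the tuple is within $O(k^2/m)$ of a uniform $k$-tuple of $[N]$. So the mean matrix $B$ of a block satisfies $\|B-J\|_{1\to1}\le N^{-1/3}$ for large $N$. A composition of $3(C_0+1)k$ independent blocks has $N^{O(k^2)}$ seeds and meets the hypothesis of Proposition \ref{pro:correct} with $\eta=1/2$.

\emph{Computing the error.} A \emph{history} from $x$ to $y$ records all intermediate positions of the entries of $x$ and the round function values they read. Equal arguments of the same function must give equal values. A history with $e$ distinct pairs of a function and an argument has probability $2^{-we}$.

Classify histories by which entries lie in the active window at each update, and by the order relations among the arguments of each function. There are $O_k(1)$ classes, and $e$ is constant on each. Add one integer variable for the quotient in every reduction modulo $m$. The histories of a class then correspond one-to-one to the integer points of a polytope in $O_k(1)$ dimensions, given by $O_k(1)$ linear constraints with coefficients of $O(\log N)$ bits. Barvinok's algorithm \cite{Barvinok} counts the integer points of a rational polytope of fixed dimension in polynomial time. Hence $\delta(x\to y)$ is computable in time $(\log N)^{O_k(1)}$.

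The same bound holds for $\kappa_\iota$ by Lemma \ref{lem:decoder}, and for evaluating $\pi_s$, $\sigma_r$ and their inverses. Proposition \ref{pro:correct} now gives the theorem.\hfill$\blacksquare$

\end{document}
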